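\documentclass[oneside]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ovl}[1]{\overline{#1}}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\modulus}{mod}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Removability of boundaries of polynomial Fatou components]{Dirichlet energy and the removability of boundaries of bounded polynomial Fatou components}
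\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Roesch and Yin, a bounded Fatou component of a polynomial is a Jordan disk unless it is eventually mapped to a Siegel disk. Gao, Zeng and Zheng recently showed that these Jordan curves have zero area. We prove that they are conformally removable, and in fact removable for continuous functions of finite Dirichlet energy. There is no restriction on the degree, or on the number, order or recurrence of the critical points.

The main step is a self-improving inequality for the energy of cutoff functions that have bounded variation along the curve.
\end{abstract}

\maketitle

\section{Introduction}

A compact set $E\subset\C$ is \emph{conformally removable} if every homeomorphism of the sphere that is conformal off $E$ is a M\"obius map. In dynamics, removability is used to upgrade topological conjugacies to conformal ones. Most known examples come from the geometric criteria of Jones and Jones--Smirnov \cite{Jo,JS}, and so require control of the critical orbits, such as non-recurrence \cite{CJY} or a summability condition \cite{GS}. Connected Julia sets of geometrically finite polynomials are removable as well \cite{LMMN}. Kahn \cite{Ka} allowed arbitrary recurrence for finitely renormalizable quadratic polynomials with all cycles repelling, using Yoccoz's divergent series of moduli, which is special to simple critical points.

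This note concerns the boundary of a bounded attracting or parabolic Fatou component of an arbitrary polynomial. Roesch and Yin \cite{RY} proved that it is a Jordan curve, by means of the enhanced nest \cite{KSS} and the Covering Lemma \cite{KL}, and that it carries no invariant line field. Roesch asked whether it has zero area, and Gao, Zeng and Zheng \cite{GZZ} have shown that it does. Zero area is necessary for removability but not sufficient, so this leaves open whether the curve is removable. We show that it always is.

\begin{theorem}[Removability]
\label{Thm:Main}
Let $f$ be a polynomial of degree at least $2$, and let $U$ be a bounded Fatou component of $f$ that is eventually mapped to an attracting or parabolic component. Then $\partial U$ has zero area, and for every open set $O\subset\C$ the following hold:
\begin{enumerate}
\item every continuous function on $O$ that belongs to $W^{1,2}(O\sm\partial U)$ belongs to $W^{1,2}(O)$;
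\item every topological embedding $O\to\C$ that is conformal (respectively, $K$-quasiconformal) on $O\sm\partial U$ is conformal (respectively, $K$-quasiconformal) on $O$.
\end{enumerate}
\end{theorem}

The difficulty lies at persistently recurrent critical points on $\partial U$. They are surrounded by annuli of definite modulus, but a homeomorphism that is conformal only off $\partial U$ need not respect moduli. We therefore study the least energy $e_m$ of a cutoff function in the $m$th piece of the enhanced nest that has \emph{bounded variation along $\partial U$}. Pulling back through $s$ levels multiplies energy by a degree as large as $N^s$. However, a cutoff function needs correcting only along $\partial U$, where the pullback is one-to-one. This leads to the inequality
\[
e_m\le CN^s+C\theta^s e_m,\qquad \theta<1,
\]
and a fixed large $s$ gives a bound for $e_m$ independent of $m$. We add a few comments.

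\begin{remark}[Welding]
By Theorem~\ref{Thm:Main}, the conformal welding homeomorphism of $\partial U$ determines $\partial U$ up to a M\"obius map.
\end{remark}

\begin{remark}[Area]
The statement about area is the theorem of \cite{GZZ}. We obtain it again along the way, but we use their key observation: a set on which $f$ is injective misses a definite share of the area near a critical point. Lemma~\ref{Lem:Area} applies this observation to unions of puzzle pieces and iterates it.
\end{remark}

\begin{remark}[Related criteria]
Almost every level set of our cutoff functions meets $\partial U$ in a finite set. The idea of proving removability with curves that cross the set rarely goes back to Ahlfors and Beurling \cite{AB}, and is central to the work of Ntalampekos \cite{Nt} and of Kavvadias, Miller and Schoug \cite{KMS}. Lemma~\ref{Lem:Criterion} is a criterion of this kind, which we prove directly.
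\end{remark}

\section{Preliminary lemmas}

In this section $\Gamma\subset\C$ is an arbitrary Jordan curve. We write $|E|$ for the area of a set $E$, $B(x,r)$ for Euclidean disks, and
\[
\En(\phi)=\int_\C|\nabla\phi|^2
\]
for the Dirichlet energy of a real function $\phi$.

We call $\phi$ \emph{admissible near $x$} if it is continuous and of class $W^{1,2}$ near $x$ and, in case $x\in\Gamma$, has bounded variation on an arc of $\Gamma$ around $x$. This property is preserved by linear combinations, maxima and minima. A function on $\C$ is \emph{admissible} if it has compact support and is admissible near every point.

An \emph{$L$-bump at $x$} is an admissible function $\chi\colon\C\to[0,1]$, together with a radius $r>0$, such that $\chi=1$ on the \emph{inner disk} $B(x,r)$ and $\supp\chi$ lies in the \emph{outer disk} $B(x,R)$, where $R=Lr$. Its \emph{weight} is $R^2\En(\chi)$. A point $x\in\Gamma$ is \emph{tame} if, for some $L$, there are $L$-bumps at $x$ of arbitrarily small radius and of energy at most $L$.

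\begin{lemma}
\label{Lem:Green}
Let $u\in W^{1,2}(\C\sm\Gamma)$ be continuous on $\C$ with compact support, and let $\phi$ be admissible. Then $\int_{\C\sm\Gamma}du\wedge d\phi=0$.
\end{lemma}

\begin{proof}
Let $\Omega$ be a component of $\widehat\C\sm\Gamma$. It suffices to show that
\begin{equation}
\label{Eq:Green}
\int_\Omega du\wedge d\phi=\int_{\partial\Omega}u\,d\phi,
\end{equation}
where the right side is a Stieltjes integral, because the two components induce opposite orientations on $\Gamma$. By Carath\'eodory's theorem we may take $\Omega=\D$ and $u,\phi\in W^{1,2}(\D)\cap C(\ovl\D)$. Dilation and mollification approximate such functions by smooth ones, uniformly and in $W^{1,2}$.

If $u$ is smooth, we approximate $\phi$ and use Stokes' theorem to see that the left side equals $-\int_{\partial\D}\phi\,du$. Integration by parts gives \eqref{Eq:Green}. For general $u$ we approximate $u$. The right side converges because $\phi$ has bounded variation on $\partial\D$.
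\end{proof}

The next lemma makes a function admissible at a cost that is additive, however much the corrections overlap.

\begin{lemma}
\label{Lem:Patch}
Let $\phi\in W^{1,2}(\C)$ be continuous with compact support. Let $\chi_i\colon\C\to[0,1]$ be countably many admissible functions supported in open sets $B_i$, and let $a_i>\osc_{B_i}\phi$. Assume that every point of $\Gamma$ has a neighborhood in $\C$ on which either $\phi$ is constant or some $\chi_i$ equals $1$. Then there is an admissible function $\tilde\phi$, equal to $\phi$ outside finitely many of the sets $\supp\chi_i$, such that
\[
|\tilde\phi-\phi|\le 2\sup_i a_i,\qquad \En(\tilde\phi)\le\En(\phi)+4\sum_i a_i^2\,\En(\chi_i).
\]
\end{lemma}

\begin{proof}
Since $\Gamma$ is compact, we may assume that the family is finite. Choose $x_i\in B_i$ and set $h_i=\phi(x_i)+a_i(2\chi_i-1)$. In $B_i$ we have $h_i>\phi$ where $\chi_i=1$, and $h_i<\phi$ where $\chi_i=0$. Put $\phi_i=\max(\phi,h_i)$ in $B_i$ and $\phi_i=\phi$ elsewhere. Then $\phi_i=\phi$ off $\supp\chi_i$. Define $\tilde\phi=\max(\phi,\phi_1,\phi_2,\dots)$.

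Locally, $\tilde\phi$ is the maximum of $\phi$ and some of the $h_i$. So it is continuous and of class $W^{1,2}$, and almost everywhere $\nabla\tilde\phi$ equals $\nabla\phi$ or one of the $\nabla h_i$. Both estimates follow. Near a point of $\Gamma$, the function $\phi$ is either constant or smaller than some $h_i$, in which case it can be dropped from the maximum. Hence $\tilde\phi$ is admissible.
\end{proof}

\begin{lemma}
\label{Lem:Tame}
Any set $T$ of tame points has zero area. For every $\eps>0$, it is covered by the inner disks of countably many bumps at points of $T$, with outer radii less than $\eps$ and total weight less than $\eps$.
\end{lemma}

\begin{proof}
Let $\chi$ be an $L$-bump at $x$ of radius $r$ and energy at most $L$. Since $\chi|_\Gamma$ has bounded variation, $\Gamma\cap\{\chi=t\}$ is finite for almost every $t$. The reduced boundary of $\{\chi>t\}$ lies in $\{\chi=t\}$, so the co-area formula gives $\int_\Gamma|\nabla\chi|=0$. Combined with the isoperimetric inequality, it also gives $\int_\C|\nabla\chi|\ge2\pi r$. By the Cauchy--Schwarz inequality,
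\[
(2\pi r)^2\le L\,|B(x,Lr)\sm\Gamma|.
\]
Thus no tame point is a density point of $\Gamma$, and $|T|=0$.

For an integer $L\ge1$, let $T_L\subset T$ consist of the points that are tame with constant $L$, and let $O_L\supset T_L$ be open. At each point of $T_L$ choose an $L$-bump with energy at most $L$, outer radius less than $\eps$, and inner disk in $O_L$. By the Besicovitch covering theorem, countably many of these inner disks cover $T_L$ with universally bounded overlap. The total weight of the corresponding bumps is at most a universal constant times $L^3|O_L|$. Choose $O_L$ so that this is less than $2^{-L}\eps$, and take the union over $L$.
\end{proof}

\begin{lemma}
\label{Lem:Criterion}
Suppose that all but countably many points of $\Gamma$ are tame. Then $|\Gamma|=0$, and for every open set $O$, every continuous function $u$ on $O$ that belongs to $W^{1,2}(O\sm\Gamma)$ belongs to $W^{1,2}(O)$.
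\end{lemma}

\begin{proof}
Lemma~\ref{Lem:Tame} gives $|\Gamma|=0$, so $\nabla u$ is defined almost everywhere. Let $\psi\in C_c^\infty(O)$, and let $\phi_0$ be a compactly supported $\lambda$-Lipschitz function that equals $\operatorname{Re}z$ near $\supp\psi$.

Choose an open set $G\subset\R$ of length less than $\eps$ that contains the values of $\phi_0$ at all non-tame points of $\Gamma$. Compose $\phi_0$ with $t\mapsto\int_0^t\mathbf 1_{\R\sm G}$. The resulting function is $\lambda$-Lipschitz, compactly supported, $\eps$-close to $\phi_0$, and constant near each non-tame point. Apply Lemma~\ref{Lem:Patch} to it, with the bumps from Lemma~\ref{Lem:Tame} and $a_i=3\lambda R_i$, where $R_i$ are the outer radii.

As $\eps\to0$, we obtain admissible functions of bounded energy that converge uniformly to $\phi_0$. Their gradients therefore converge weakly in $L^2$ to $\nabla\phi_0$. Lemma~\ref{Lem:Green}, applied to $\psi u$, gives in the limit
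\[
\int_{\C\sm\Gamma}d(\psi u)\wedge d\phi_0=0,\qquad\text{that is,}\qquad\int_O(\psi\,\partial_yu+u\,\partial_y\psi)=0.
\]
Using $\operatorname{Im}z$ instead gives the same identity for $\partial_x$. Hence $\nabla u$ is the distributional gradient of $u$ in $O$.
\end{proof}

For a bounded simply connected domain $Q$, let $\dist_Q$ be its hyperbolic distance and $B_Q(w,\rho)$ a hyperbolic disk. We record a standard distortion estimate (compare \cite{CJY}).

\begin{lemma}
\label{Lem:Distortion}
For $N\ge1$ and $0<\rho<\rho'$ there is $C$ with the following property. Let $g\colon P\to Q$ be a proper holomorphic map of degree at most $N$ between bounded simply connected domains, let $x\in P$, and let $\delta=\dist(x,\partial P)$. Then $g(B(x,\delta/C))\subset B_Q(g(x),\rho)$. The component of $g^{-1}(B_Q(g(x),\rho'))$ containing $x$ has hyperbolic diameter at most $C$ in $P$ and lies in $B(x,C\delta)$.
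\end{lemma}

\begin{proof}
The first claim follows from the Schwarz lemma. After uniformization, with $g(x)$ sent to $0$, the map $g$ is a Blaschke product with at most $N$ factors. Where $|g|<t<1$, some factor has modulus less than $t^{1/N}$. So the preimage in question is covered by $N$ hyperbolic disks of bounded radius, and its components have bounded hyperbolic diameter. The last claim follows from Koebe's theorem.
\end{proof}

\section{Proof of Theorem~\ref{Thm:Main}}

We begin with some reductions. Statement (2) follows from (1) and $|\partial U|=0$. Indeed, on any $O'\Subset O$, the energy of the embedding off $\partial U$ is bounded by a multiple of the area of the image. So the embedding is in $W^{1,2}_{\rm loc}(O)$, and it satisfies the dilatation bound almost everywhere.

Zero area and property (1) are local, are preserved by quasiconformal maps, pass to closed subsets, and hold for finite sets. An iterate of $f$ is locally conformal outside a finite set, so we may assume that $U$ is periodic. We then pass to an iterate and straighten a polynomial-like restriction around the component of the filled Julia set that contains $U$, as in \cite{RY}. From now on, $f(U)=U$, the Julia set is connected, and $\Gamma=\partial U$.

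By \cite{RY}, $\Gamma$ is a Jordan curve and $f|_\Gamma$ is topologically conjugate to $z\mapsto z^d$ on the unit circle, with $d\ge2$. We use the puzzle associated with $U$ in \cite{RY,Ze}, in the form given in \cite[Section 3]{GZZ}. Its pieces are Jordan disks, each with a depth $n\ge0$, and have the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item If two pieces meet, then the deeper one lies in the other, and they coincide if their depths agree. The pieces of depth $n+1$ are the components of the preimages of the pieces of depth $n$.
\item A piece that meets $\Gamma$ meets it in an open arc.
\item Every non-preperiodic $x\in\Gamma$ lies in a piece $P_n(x)$ of each depth $n$, and $\diam P_n(x)\to0$.
\item Every non-preperiodic $x\in\Gamma$ is conical or has a persistent $\omega$-limit set.
\end{enumerate}
Here $x$ is \emph{conical} if there are a Jordan disk $Q$, a compact set $A\subset Q$ and times $n_j\to\infty$ such that $f^{n_j}(x)\in A$ and $f^{n_j}$ has bounded degree on the component of $f^{-n_j}(Q)$ containing $x$. A set $\omega\subset\Gamma$ is \emph{persistent} if it is an infinite minimal set, it contains a critical point, and its critical points are persistently recurrent. The last condition means that, for each piece $P$ containing one of these critical points, only finitely many pieces $P'$ containing one of them have $f(P')$ mapped univalently onto $P$ by an iterate of $f$. For (P1)--(P3), see \cite[Proposition 3.1]{GZZ} and its proof. For (P4), see \cite[Corollary 3.6 and the proof of Proposition 3.4]{GZZ}.

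A proper local homeomorphism between open arcs is a homeomorphism. Hence (P2) gives:
\begin{equation}
\label{Eq:Arc}
\text{if $P$ and $f^n(P)$ are pieces and $P\cap\Gamma\neq\emptyset$, then $f^n\colon P\cap\Gamma\to f^n(P)\cap\Gamma$ is bijective.}
\end{equation}
If $n\ge0$ is the first time that $f^n(x)$ lies in a piece $K$, the component $P$ of $f^{-n}(K)$ containing $x$ is the \emph{landing piece} of $x$ to $K$. By (P1), the pieces $P,f(P),\dots,f^n(P)$ are pairwise disjoint. So all points of $P$ land at the same time, and two landing pieces to $K$ are equal or disjoint. Moreover, $\deg(f^n|_P)\le N_0$, where $N_0$ is the product of the local degrees of $f$ at its finite critical points.

We also need the complex bounds for the enhanced nest of \cite{KSS}. They are proved in \cite[Sections 8--11]{KvS}; see also \cite{QY,YZ} and \cite[Section 10]{CDKS}.

\begin{lemma}[\cite{KvS}]
\label{Lem:Nest}
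Let $\omega\subset\Gamma$ be persistent and let $c\in\omega$ be critical. There are $N\ge1$, $\mu>0$ and pieces $c\in K_m^-\Subset K_m\Subset K_m^+$, for $m\ge1$, with $\diam K_m^+\to0$, such that:
\begin{enumerate}
\item $K_{m+1}\subset K_m^-$, and an iterate of $f$ maps $K_{m+1}$ onto $K_m$ with degree at most $N$;
\item $\omega\cap K_m^+\subset K_m^-$;
\item $\modulus(K_m^+\sm\ovl{K_m})\ge\mu$ and $\modulus(K_m\sm\ovl{K_m^-})\ge\mu$;
\item $B(c,\mu\diam K_m)\subset K_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cited bounds are stated for non-renormalizable, persistently recurrent complex box mappings, so we only have to specify one. By (P3) and compactness, the pieces of depth $n$ that meet $\omega$ shrink uniformly. Hence there is $k$ with $P_k(y)\Subset P_0(y)$ for all $y\in\omega$. Pulling back, $P_{n+k}(y)\Subset P_n(y)$ for all $n$.

Take $V=P_n(c)$ with $n$ large. Then $f^j(\partial V)\cap\ovl V=\emptyset$ for all $j\ge1$. For $j\le k$ this holds because $c$ is not periodic. For $j>k$, a failure would give a pullback of $P_{n-k}(c)$ that is deeper than $V$ and meets $\partial V$. Add to $V$ the landing pieces to $V$ of the other critical points of $\omega$. Restrict the first return map of this union to the finitely many components of its domain that meet $\omega$. The result is a persistently recurrent box mapping whose critical points lie in $\omega$.

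If $f^p$ maps a piece $P'$ onto a piece $P\supsetneq P'$, then by \eqref{Eq:Arc} and the conjugacy with $z^d$, only a periodic point of $\Gamma$ can stay in $P'$ under all iterates of $f^p$. So the box mapping is not renormalizable, and we let $(K_m)$ be its enhanced nest. The same fact shows that $\omega\cap K_m\not\subset K_{m+1}$, which forces $K_{m+1}\subset K_m^-$. Finally, (2) implies that the depth of $K_m^+$ tends to infinity, since $c$ is not isolated in $\omega$.
\end{proof}

On a general Jordan curve it is not clear that there are any bumps. We construct them from the dynamics.

\begin{lemma}
\label{Lem:Base}
If $A\subset O\subset\C$, with $A$ compact and $O$ open, then there is an admissible function $\chi\colon\C\to[0,1]$ with $\chi=1$ on $A$ and $\supp\chi\subset O$.
\end{lemma}

\begin{proof}
Taking finite maxima, it suffices to make $\chi=1$ near a single point $y\in O$. This is trivial unless $y\in\Gamma$.

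Periodic points are dense in $\Gamma$, and all but finitely many of them are repelling and lie on no critical orbit. Let $p$ be such a point, of period $q$. Let $h$ be the inverse branch of $f^q$ fixing $p$, on a small disk $D$ centered at $p$. It maps a small closed arc $J\subset\Gamma\cap D$ around $p$ into itself. Choose an iterated preimage $p'\ne p$ of $p$ in the interior of $J$, and let $h'$ be the corresponding inverse branch, with $h'(p)=p'$. For large $n$, the univalent maps $g_1=h^n$ and $g_2=h'\circ h^n$ send $D$ onto disjoint subsets of $D$, and send $J$ into $J$ preserving orientation.

Make this construction on both sides of $y$, along a small arc of $\Gamma$ in $O$. Choose the two disks to be disjoint, contained in $O$, and at positive distance from $y$. Removing the interiors of the two arcs $J$ leaves disjoint closed arcs $\Gamma_1\ni y$ and $\Gamma_0$. Let $\phi\colon\C\to[0,1]$ be Lipschitz with compact support in $O$, equal to $1$ near $\Gamma_1$ and to $0$ near $\Gamma_0$. We now modify $\phi$ inside each disk $D$ so that it becomes monotone on $J$ and is unchanged on $\Gamma\sm J$.

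Order $J$ from $\Gamma_0$ to $\Gamma_1$. For a word $w$ in the letters $1,2$, let $g_w$ be the corresponding composition. Define $\psi_w$ on $J$ to be $0$ before $g_w(J)$, $\phi\circ g_w^{-1}$ on $g_w(J)$, and $1$ after $g_w(J)$. Put $\eta=\frac12(\psi_1+\psi_2)-\phi$ on $J$ and $\eta=0$ on $\Gamma\sm J$. Since $\phi$ is constant near the ends of $J$, the function $\eta$ is locally Lipschitz on $\Gamma$ for the Euclidean distance, and hence Lipschitz. Extend it to a Lipschitz function with compact support in $D$, and set
\[
\phi_n=\phi+\sum_{|w|<n}2^{-|w|}\,\eta\circ g_w^{-1},
\]
where each term is zero outside $g_w(D)$. The terms with $|w|=j$ have disjoint supports, so their sum has supremum norm $2^{-j}\|\eta\|_\infty$ and energy $2^{-j}\En(\eta)$. Thus $\phi_n$ converges uniformly and in $W^{1,2}$.

As $g_w^{-1}$ is an iterate of $f$, the function $\eta\circ g_w^{-1}$ vanishes on $\Gamma\sm g_w(J)$. On $J$ we have $\psi_w+\eta\circ g_w^{-1}=\frac12(\psi_{w1}+\psi_{w2})$. By induction, $\phi_n=2^{-n}\sum_{|w|=n}\psi_w$ on $J$, which is within $2^{-n}$ of a monotone function. So the limit is monotone on $J$. After both modifications, truncate the values to $[0,1]$.
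\end{proof}

Admissible functions can be pulled back, since $f|_\Gamma$ is a local homeomorphism. Let $x\in\Gamma$, and let $Q$ be a bounded simply connected domain containing $w=f^n(x)$. Suppose that $f^n$ has degree at most $M$ on the component of $f^{-n}(Q)$ containing $x$. Let $\chi\colon\C\to[0,1]$ be admissible, equal to $1$ on $B_Q(w,\rho)$ and supported in $B_Q(w,\rho')$. The \emph{pullback of $\chi$ to $x$} is the function equal to $\chi\circ f^n$ on the component of $f^{-n}(B_Q(w,\rho'))$ containing $x$, and to zero elsewhere. By Lemma~\ref{Lem:Distortion}, it is an $L$-bump at $x$ with $L=L(M,\rho,\rho')$, whose outer disk contains that component. Its energy is at most $M\En(\chi)$.

\begin{lemma}
\label{Lem:Conical}
Conical points of $\Gamma$ are tame.
\end{lemma}

\begin{proof}
Let $A\subset Q$ and $n_j$ be as in the definition. Lemma~\ref{Lem:Base} gives an admissible function supported in $Q$ and equal to $1$ on the hyperbolic $1$-neighborhood of $A$. Its pullbacks to $x$ by $f^{n_j}$ are bumps with bounded $L$ and bounded energy. Their radii tend to zero, because $f^{n_j}$ maps the inner disk into $Q$, while $x$ is a limit of escaping points.
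\end{proof}

Now fix a persistent set $\omega$, a critical point $c\in\omega$, and a nest as in Lemma~\ref{Lem:Nest}. Put $\ell_m=\diam K_m$. Below, $C$ denotes constants that depend on these data but not on the levels $m$ and $s$.

Let $W$ be the union of the pieces of some fixed depth that meet $\omega$. Take this depth so large that all critical points in $W$ belong to $\omega$. Suppose that $x,\dots,f^n(x)\in W$ and that $Q\subset W$ is a simply connected domain containing $f^n(x)$. By (P1), the successive pullbacks of $Q$ along this orbit lie in $W$. Therefore
\begin{equation}
\label{Eq:CV}
\text{on the component of $f^{-n}(Q)$ containing $x$, all critical values of $f^n$ lie in $\omega$.}
\end{equation}
Choose an open set $W'\supset\omega$ with $\ovl{W'}\cup f(\ovl{W'})\subset W$. Near $c$, let $\tau\neq\mathrm{id}$ be a conformal map of finite order with $\tau(c)=c$ and $f\circ\tau=f$. After discarding finitely many levels, we may assume that $K_m^+\subset W'$, that $c$ is the only critical point in $K_m$, that $f$ is injective on $K_m\cap\Gamma$, and that $\tau(K_m)=K_m$ with $|\tau'|^2\ge1/2$ on $K_m$.

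Set $Q_m=B(c,2\ell_m)$ if this disk lies in $K_m^+$, and $Q_m=K_m^+$ otherwise. In both cases $K_m$ has hyperbolic diameter at most $C$ in $Q_m$, and $\dist(z,\partial Q_m)\le3\ell_m$ for $z\in K_m$.

Suppose that $x,\dots,f^n(x)\in W$ and that $n$ is the first landing time of $x$ to $K$, where $K$ is $K_m$ or $K_m^-$. Let $P^+$ be the component of $f^{-n}(K_m^+)$ containing $x$. By \eqref{Eq:CV} and Lemma~\ref{Lem:Nest}(2), all critical values of $f^n|_{P^+}$ lie in $K$. So the preimage of $K$ in $P^+$ is connected, and
\begin{equation}
\label{Eq:Degree}
\deg(f^n|_{P^+})\le N_0.
\end{equation}

Let $\PP_m$ be the family of landing pieces to $K_m$ of those points of $\Gamma$ whose orbits stay in $W$ until they land. Let $Z_m$ be the union of these disjoint pieces. Note that $K_m\in\PP_m$ and $Z_{m+1}\subset Z_m$.

\begin{lemma}
\label{Lem:Area}
There is $\theta\in(0,1)$ such that $|Z_{m+s}\cap K_m|\le\theta^s|K_m|$ for all $m$ and $s$.
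\end{lemma}

\begin{proof}
It suffices to show that $|P\sm Z_{m+1}|\ge|P|/C$ for every $m$ and every $P\in\PP_m$.

Consider first $P=K_m$. Let $Y=(Z_{m+1}\cap K_m)\sm K_{m+1}$. We claim that $Y\cap\tau(Y)=\emptyset$. Otherwise there are pieces $P_1,P_2\in\PP_{m+1}$ in $Y$ with $\tau(P_1)\cap P_2\ne\emptyset$. The landing pieces $f(P_1)$ and $f(P_2)$ then meet, and so coincide. By \eqref{Eq:Arc}, $f(P_1\cap\Gamma)=f(P_2\cap\Gamma)$. Since $f$ is injective on $K_m\cap\Gamma$, we get $P_1=P_2$. But then $f$ is not injective on $P_1$, although $P_1$ contains no critical point. This proves the claim.

Both $Y$ and $\tau(Y)$ lie in $K_m\sm K_{m+1}$, and $|\tau(Y)|\ge|Y|/2$. Hence
\begin{equation}
\label{Eq:Hole}
|K_m\sm Z_{m+1}|\ge\tfrac13|K_m\sm K_{m+1}|\ge\tfrac13|K_m\sm K_m^-|\ge\ell_m^2/C.
\end{equation}
The last step uses the modulus--area inequality $|K_m^-|\le|K_m|/(1+4\pi\mu)$ and Lemma~\ref{Lem:Nest}(4).

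Now let $P\in\PP_m$ have landing time $n$, and let $P^*\supset P$ be the corresponding pullback of $Q_m$. By \eqref{Eq:Degree} and Lemma~\ref{Lem:Distortion}, $P$ has bounded hyperbolic diameter in $P^*$. So the hyperbolic density of $P^*$ is at most $C/\diam P$ on $P$. That of $Q_m$ is at least $1/(C\ell_m)$ on $K_m$. The Schwarz--Pick lemma gives $|(f^n)'|\le C\ell_m/\diam P$ on $P$.

A piece of $\PP_{m+1}$ inside $P$ has landing time at least $n$, so $f^n$ maps it onto a piece of $\PP_{m+1}$. Consequently $f^n(P\sm Z_{m+1})\supset K_m\sm Z_{m+1}$. Together with \eqref{Eq:Hole} and the derivative bound, this yields $|P\sm Z_{m+1}|\ge(\diam P)^2/C$, as required.
\end{proof}

By Lemma~\ref{Lem:Nest}(3), the hyperbolic diameter of $K_m^-$ in $K_m$ is at most some constant $H$. Define
\[
X_m=\{z\in K_m:\dist_{K_m}(z,\omega\cap K_m)\le H+1\}\subset\ovl{B_{K_m}(c,2H+1)},
\]
and let
\[
e_m=\inf\{\En(\chi):\ \chi\colon\C\to[0,1]\text{ is admissible},\ \chi=1\text{ on }X_m,\ \supp\chi\subset K_m\}.
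\]
This number is positive, and it is \emph{finite} by Lemma~\ref{Lem:Base}. Fix a competitor $\chi_m$ with $\En(\chi_m)\le2e_m$.

For $w\in K_m^-$, the set $X_m$ contains $B_{K_m}(w,1)$. By Koebe's theorem and Lemma~\ref{Lem:Nest}(4), it therefore contains $B(w,\ell_m/C)$. So there are $\rho,\rho'>0$, independent of $m$, such that
\begin{equation}
\label{Eq:Round}
B_{Q_m}(w,\rho)\subset X_m\subset K_m\subset B_{Q_m}(w,\rho')\qquad\text{for all }w\in K_m^-.
\end{equation}

\begin{lemma}
\label{Lem:Energy}
The sequence $e_m$ is bounded.
\end{lemma}

\begin{proof}
We show that, for all sufficiently large $s$ and all $m$,
\begin{equation}
\label{Eq:Self}
e_{m+s}\le CN^s+C\theta^se_{m+s}.
\end{equation}
Since $e_{m+s}<\infty$, fixing $s$ with $C\theta^s\le1/2$ then proves the lemma.

Let $\phi$ equal $1$ on $B_{K_m}(c,2H+2)$, vanish outside $B_{K_m}(c,2H+3)$, and be affine in $\dist_{K_m}(\cdot,c)$ on the closed annulus $S$ between these disks. By Koebe's theorem and Lemma~\ref{Lem:Nest}(4), there is $\sigma>0$, independent of $m$, such that
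\[
\dist(S,X_m\cup\partial K_m)\ge\sigma\ell_m.
\]
Moreover, $\phi$ is $\lambda$-Lipschitz with $\lambda\le C/\ell_m$, and $\En(\phi)\le C$. We cover $S\cap\Gamma$ by inner disks of bumps at points $x\in S\cap\Gamma$, all with outer radius less than $\sigma\ell_m$. There are three types of points.

\smallskip
\emph{Type 1: the orbit of $x$ reaches $K_{m+s}^-$ without leaving $W$.} Let $n$ be the first landing time, and let $P$ be the component of $f^{-n}(K_{m+s})$ containing $x$. This piece lies in the landing piece of $x$ to $K_{m+s}$, so $P\subset Z_{m+s}\cap K_m$. By \eqref{Eq:Degree} and \eqref{Eq:Round}, the pullback of $\chi_{m+s}$ to $x$ is a $C$-bump of energy at most $2N_0e_{m+s}$. Its inner and outer disks satisfy
\begin{equation}
\label{Eq:Sandwich}
B(x,r)\subset P\subset B(x,R).
\end{equation}
By Lemma~\ref{Lem:Area}, $R\le C\theta^{s/2}\ell_m$, which is less than $\sigma\ell_m$ for large $s$. The Besicovitch theorem selects countably many of these bumps whose inner disks cover all points of this type with bounded overlap. Their total weight is at most
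\[
C\,|Z_{m+s}\cap K_m|\,e_{m+s}\le C\theta^s\ell_m^2\,e_{m+s}.
\]

\emph{Type 2: $x$ is not of type 1, and its orbit leaves $W'$.} At the first exit time $n$, the point $y=f^n(x)$ lies in the compact set $f(\ovl{W'})\sm W'\subset W\sm\omega$. So $B(y,r_0)\subset W\sm\omega$ for a fixed $r_0>0$. By \eqref{Eq:CV}, this disk pulls back univalently to a domain around $x$. That domain misses $c\in\omega$, so its boundary is within distance $\ell_m$ of $x$.

Fix $\kappa\in(0,1/2)$. By Lemma~\ref{Lem:Base} and compactness, a finite collection of admissible functions contains, for each such $y$, one that equals $1$ on $B(y,\kappa r_0/4)$ and is supported in $B(y,\kappa r_0)$. By Koebe's theorem, its pullback is an $L$-bump at $x$ with $L$ universal and outer radius at most a universal multiple of $\kappa\ell_m$. Choose $\kappa$, depending only on $\sigma$, so that this radius is less than $\sigma\ell_m$. These bumps have energy at most $C$ and inner disks in $K_m$. A Besicovitch subfamily covers all points of this type and has total weight at most $C\ell_m^2$.

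\smallskip
\emph{Type 3: the orbit of $x$ stays in $W'$ and never enters $K_{m+s}^-$.} Then $c\notin\omega(x)$. Since $\omega$ is minimal, $\omega(x)$ contains a point of $W\sm\omega$. By \eqref{Eq:CV}, a small disk around that point pulls back univalently to $x$ at infinitely many times. So $x$ is conical, and hence tame. Lemma~\ref{Lem:Tame} covers all points of this type by bumps of outer radius less than $\sigma\ell_m$ and total weight at most $\ell_m^2$.

\smallskip
Let $g\colon K_{m+s}\to K_m$ be the iterate of $f$ given by Lemma~\ref{Lem:Nest}(1). Its degree is at most $N^s$. By \eqref{Eq:CV}, applied to the orbit of $c$, its critical values lie in $\omega\cap K_m\subset X_m$. Since $f(\omega)\subset\omega$, the Schwarz--Pick lemma gives $g(X_{m+s})\subset X_m$. Let $\Phi=\phi\circ g$, extended by zero. It equals $1$ on $X_{m+s}$, has compact support in $K_{m+s}$, and satisfies $\En(\Phi)\le CN^s$.

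The outer disk $B(x,R)$ of each selected bump $\chi$ lies in $K_m\sm X_m$. So $g$ maps every component of $g^{-1}(B(x,R))$ conformally onto this disk. On such a component, $\chi\circ g$ extended by zero is an admissible function of energy $\En(\chi)$, and the oscillation of $\Phi$ is less than $3\lambda R$. Call this function a \emph{lift} of $\chi$.

For bumps of types 2 and 3 we keep all lifts, of which there are at most $N^s$. \emph{For a bump of type 1 we keep only one.} To choose it, take the piece $P$ from \eqref{Eq:Sandwich}. By \eqref{Eq:Arc}, $g$ is injective on $K_{m+s}\cap\Gamma$, and every component of $g^{-1}(P)$ that meets $\Gamma$ contains an arc of $\Gamma$ mapped onto $P\cap\Gamma$. Hence exactly one component of $g^{-1}(P)$ meets $\Gamma$. We keep the lift defined on the component of $g^{-1}(B(x,R))$ that contains it. By \eqref{Eq:Sandwich}, this lift equals $1$ near every point of $\Gamma\cap g^{-1}(B(x,r))$.

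Thus near every point of $\Gamma\cap g^{-1}(S)$ one of the kept lifts equals $1$, and near every other point of $\Gamma$ the function $\Phi$ is constant. Lemma~\ref{Lem:Patch} gives an admissible function of energy at most
\[
CN^s+C\lambda^2\left(N^s\ell_m^2+\theta^s\ell_m^2e_{m+s}\right)\le CN^s+C\theta^se_{m+s}.
\]
It differs from $\Phi$ only on a compact subset of $K_{m+s}\sm X_{m+s}$. After truncation to $[0,1]$ it is a competitor for $e_{m+s}$, and \eqref{Eq:Self} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
There are only countably many preperiodic points. By Lemma~\ref{Lem:Criterion}, it suffices to show that every other point $x\in\Gamma$ is tame. By (P4) and Lemma~\ref{Lem:Conical}, we may assume that $\omega=\omega(x)$ is persistent, and we use the notation above for this set.

Choose $k$ so that the whole orbit of $f^k(x)$ lies in $W$. Since $c\in\omega(x)$, the point $f^k(x)$ has a first landing time $n_m$ to $K_m^-$ for every $m$. By \eqref{Eq:Degree}, the degree of $f^{k+n_m}$ on the pullback of $Q_m$ containing $x$ is at most $M=N_0(\deg f)^k$. By \eqref{Eq:Round}, the pullback of $\chi_m$ to $x$ is an $L$-bump with $L$ independent of $m$. Its energy is at most $2Me_m$, which is bounded by Lemma~\ref{Lem:Energy}. Its inner disk lies in the pullback of $K_m$ containing $x$, and the diameter of this piece tends to zero by (P3). Hence $x$ is tame.
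\end{proof}

\begin{thebibliography}{LMMN}

\bibitem[AB]{AB} L.~Ahlfors and A.~Beurling, \emph{Conformal invariants and function-theoretic null-sets}, Acta Math. \textbf{83} (1950), 101--129.

\bibitem[CJY]{CJY} L.~Carleson, P.~W.~Jones, and J.-C.~Yoccoz, \emph{Julia and John}, Bol. Soc. Brasil. Mat. \textbf{25} (1994), 1--30.

\bibitem[CDKS]{CDKS} T.~Clark, K.~Drach, O.~Kozlovski, and S.~van Strien, \emph{The dynamics of complex box mappings}, Arnold Math. J. \textbf{8} (2022), 319--410.

\bibitem[GZZ]{GZZ} Y.~Gao, J.~Zeng, and R.~Zheng, \emph{Zero area of boundaries of bounded Fatou domains for polynomials}, arXiv:2612.37276.

\bibitem[GS]{GS} J.~Graczyk and S.~Smirnov, \emph{Non-uniform hyperbolicity in complex dynamics}, Invent. Math. \textbf{175} (2009), 335--415.

\bibitem[Jo]{Jo} P.~W.~Jones, \emph{On removable sets for Sobolev spaces in the plane}, Essays on Fourier analysis in honor of Elias M.~Stein, Princeton Univ. Press, 1995, 250--267.

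\bibitem[JS]{JS} P.~W.~Jones and S.~Smirnov, \emph{Removability theorems for Sobolev functions and quasiconformal maps}, Ark. Mat. \textbf{38} (2000), 263--279.

\bibitem[Ka]{Ka} J.~Kahn, \emph{Holomorphic removability of Julia sets}, arXiv:math/9812164.

\bibitem[KL]{KL} J.~Kahn and M.~Lyubich, \emph{The quasi-additivity law in conformal geometry}, Ann. of Math. (2) \textbf{169} (2009), 561--593.

\bibitem[KMS]{KMS} K.~Kavvadias, J.~Miller, and L.~Schoug, \emph{Conformal removability of $\mathrm{SLE}_4$}, arXiv:2209.10532.

\bibitem[KSS]{KSS} O.~Kozlovski, W.~Shen, and S.~van Strien, \emph{Rigidity for real polynomials}, Ann. of Math. (2) \textbf{165} (2007), 749--841.

\bibitem[KvS]{KvS} O.~Kozlovski and S.~van Strien, \emph{Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials}, Proc. Lond. Math. Soc. (3) \textbf{99} (2009), 275--296.

\bibitem[LMMN]{LMMN} M.~Lyubich, S.~Merenkov, S.~Mukherjee, and D.~Ntalampekos, \emph{David extension of circle homeomorphisms, welding, mating, and removability}, arXiv:2010.11256.

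\bibitem[Nt]{Nt} D.~Ntalampekos, \emph{Metric definition of quasiconformality and exceptional sets}, Math. Ann. \textbf{389} (2024).

\bibitem[QY]{QY} W.~Qiu and Y.~Yin, \emph{Proof of the Branner--Hubbard conjecture on Cantor Julia sets}, Sci. China Ser. A \textbf{52} (2009), 45--65.

\bibitem[RY]{RY} P.~Roesch and Y.~Yin, \emph{Bounded critical Fatou components are Jordan domains for polynomials}, Sci. China Math. \textbf{65} (2022), 331--358.

\bibitem[YZ]{YZ} Y.~Yin and Y.~Zhai, \emph{No invariant line fields on Cantor Julia sets}, Forum Math. \textbf{22} (2010), 75--94.

\bibitem[Ze]{Ze} J.~Zeng, \emph{Most Fatou and Julia components are small for polynomials}, Nonlinearity \textbf{39} (2026), no.~7, 075012.

\end{thebibliography}

\end{document}
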